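\documentclass{amsart}
\usepackage{amssymb,booktabs}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathbb{H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arcsinh}{arcsinh}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{que*}{Question}
\newtheorem*{Cons*}{Construction}
\numberwithin{equation}{section}

\begin{document}

\title[Ramanujan surfaces of prescribed genus]{Ramanujan surfaces of prescribed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed hyperbolic surface with $\lambda_1>\frac14$ exists in every genus $2\leq g\leq 215731$, and that one with $\lambda_1>\frac15$ exists in every genus $g\geq 2$.
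\end{abstract}

\maketitle

\section{Introduction}
For $g\geq 2$, denote by $\Lambda(g)$ the supremum of the first positive Laplace eigenvalue $\lambda_1$ over all closed oriented hyperbolic surfaces of genus $g$. Huber \cite{Hub74} proved that $\limsup_{g\to\infty}\Lambda(g)\leq\frac14$. A surface with $\lambda_1\geq\frac14$ is called a \emph{Ramanujan surface}. The following problem is Question 3 of Shen-Wu \cite{SW25}; see also \cite{FBP23}.

\begin{que*}
Is every integer $g\geq 2$ the genus of a closed Ramanujan surface?
\end{que*}

Earlier work on $\Lambda(g)$ falls into three groups.\\

\noindent\emph{Congruence surfaces}: Buser-Burger-Dodziuk \cite{BBD88} glued the cusps of modular curves in pairs and obtained closed surfaces of large genus with $\lambda_1\geq\frac3{16}-\epsilon$. Brooks-Makover \cite{BM01} combined conformal compactification with the addition of handles to reach all sufficiently large genera.\\

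\noindent\emph{Random surfaces}: Hide-Magee \cite{HM23} constructed closed surfaces of growing genus with $\lambda_1\to\frac14$. Nearly optimal gaps are now known in the Weil-Petersson model \cite{AM25,HMT25}, the covering model \cite{MPvH25} and the Brooks-Makover model \cite{SW25}. Very recently He-Sun-Wu \cite{HSW26} proved that $\Lambda(g)>\frac14$ for all sufficiently large $g$. Their theorem is asymptotic and does not name a genus for which it holds.\\

\noindent\emph{Individual genera}: Ramanujan surfaces are known in genera $2$ to $7$, $14$ and $17$; see Fortier Bourque-Petri \cite{FBP23}. Shen-Wu \cite{SW25} observed that filling cusps strictly increases the spectral gap. They thus obtained one Ramanujan surface from each modular curve of genus at least $2$ for which Booker-Lee-Str\"ombergsson \cite{BLS20} verified Selberg's conjecture.\\

Our first result replaces these scattered genera by an unbroken range.

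\begin{theorem}\label{mt-1}
For every integer $2\leq g\leq 215731$, there exists a closed hyperbolic surface of genus $g$ with $\lambda_1>\frac14$.
\end{theorem}

This falls short of a full answer to the Question. Together with \cite{HSW26}, it leaves finitely many genera undecided, all of them larger than $215731$. For those we prove a weaker bound, which has no exceptions.

\begin{theorem}\label{mt-2}
For every integer $g\geq2$, there exists a closed hyperbolic surface of genus $g$ with $\lambda_1>\frac15$.
\end{theorem}

Theorem \ref{mt-1} rests on the following gluing result, in which nothing is lost at the threshold $\frac14$.

\begin{theorem}\label{mt-3}
Let $Y$ be a connected oriented hyperbolic surface of finite area, with genus $g_0$ and $n$ cusps, such that $\Spec(\Delta_Y)\cap(0,\frac14)=\emptyset$. Then for every integer $k\geq0$ with $2k<n$ and $g_0+k\geq2$, there exists a closed hyperbolic surface of genus $g_0+k$ with $\lambda_1>\frac14$. If $k\geq1$, its systole can be taken arbitrarily small.
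\end{theorem}

The case $k=0$ is \cite[Proposition 2.1]{SW25}.\\

\noindent\textbf{Strategy on the proofs.}
For Theorem \ref{mt-3} we fill $n-2k$ cusps as in \cite{SW25}, and glue the others in pairs as in \cite{BBD88}. The usual tool for the second step is the convergence of eigenvalues below $\frac14$, due to Colbois-Courtois \cite{CC89}. It only yields $\frac14-\epsilon$, because eigenvalues of the glued surfaces accumulate at $\frac14$. We show instead that at the energy $\frac14$, a cusp and a thin collar are controlled by the same Robin boundary condition. Filling a single cusp makes the second Robin eigenvalue of a large compact core strictly positive, and this survives the gluing.

A modular curve of level $N$ then yields an interval of genera of relative length about $6/N$. We cover the range of Theorem \ref{mt-1} by $118$ such intervals.

For Theorem \ref{mt-2} we follow the idea of \cite{BM01} and add genus to a congruence surface, but with explicit constants. We replace the tip of one wide cusp by a surface of the missing genus, and control the loss by Hardy inequalities.\\

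\noindent\textbf{Plan of the paper.}
Section \ref{s-pre} collects the inequalities and the arithmetic results that we use. Theorem \ref{mt-3} is proved in Section \ref{s-glue}, Theorem \ref{mt-1} in Section \ref{s-mod}, and Theorem \ref{mt-2} in Section \ref{s-all}.

\section{Preliminaries}\label{s-pre}
All functions are real valued. We write $dA_X$ for the area form of the complete hyperbolic metric on $X$. The Dirichlet integral $\int|\nabla f|^2$ depends only on the conformal structure, so we write it without an area form.

\subsection{Two inequalities}
The first lemma is the classical vector field form of Hardy's inequality.

\begin{lemma}\label{l-hardy}
Let $\Omega$ be a compact Riemannian surface with piecewise smooth boundary and outward unit normal $\nu$. Let $w\geq0$ be a smooth function and $V$ a smooth vector field. Then for every $f\in H^1(\Omega)$,
\[
\int_\Omega w|\nabla f|^2\geq\int_\Omega\left(\dv(wV)-w|V|^2\right)f^2\,dA-\int_{\partial\Omega}w\langle V,\nu\rangle f^2\,ds.
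\]
\end{lemma}
\begin{proof}
Expand $\int_\Omega w|\nabla f+fV|^2\geq0$ and integrate $\langle wV,\nabla(f^2)\rangle$ by parts.
\end{proof}

The second is a version of Ahlfors' lemma \cite{Ahl38}.

\begin{lemma}\label{l-ahl}
Let $X$ be a closed Riemann surface of genus at least $2$ and $\Sigma\subset X$ a finite set. Let $\hat g$ be a conformal metric on $X\setminus\Sigma$ that is $C^1$ and piecewise smooth, with curvature $\hat K\geq-1$ and area form $d\hat A$. If $d\hat A/dA_X\to\infty$ at the points of $\Sigma$, then $dA_X\leq d\hat A$.
\end{lemma}
\begin{proof}
Write $dA_X=e^{2v}d\hat A$. As $v$ is $C^1$ and piecewise smooth, the equation $\dv\nabla v=\hat K+e^{2v}$ holds weakly for $\hat g$. The function $v_+=\max(v,0)$ has compact support in $X\setminus\Sigma$. Hence
\[
0\geq-\int|\nabla v_+|^2=\int v_+(\hat K+e^{2v})\,d\hat A\geq\int v_+(e^{2v}-1)\,d\hat A,
\]
which forces $v_+=0$.
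\end{proof}

\subsection{Arithmetic input}
For a congruence subgroup of $\mathrm{PSL}(2,\Z)$, the continuous spectrum is $[\frac14,\infty)$ and the only residual eigenvalue is $0$; see \cite[Chapter 11]{Iwa02}. The first two results below, proved for cusp forms, may therefore be stated for the whole spectrum.

\begin{theorem}[{\cite[Theorem 1.1]{BLS20}}]\label{t-bls}
For $N\leq226$, the spectrum of $\Gamma(N)\backslash\H$ does not meet $(0,\frac14)$.
\end{theorem}

\begin{theorem}[Kim-Sarnak \cite{KS03}]\label{t-ks}
For every congruence subgroup $\Gamma$, the spectrum of $\Gamma\backslash\H$ does not meet $(0,\frac{975}{4096})$.
\end{theorem}

\begin{theorem}[Schoenfeld \cite{Sch76}]\label{t-prime}
For $x\geq2010760$, the interval $(x,x+\frac{x}{16597})$ contains a prime.
\end{theorem}

\section{Gluing cusps at the threshold}\label{s-glue}
Let $Y$, $g_0$, $n$ and $k$ be as in Theorem \ref{mt-3}. For a domain $\Omega$ in a hyperbolic surface, set
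\[
Q_\Omega(f)=\int_\Omega|\nabla f|^2-\frac14\int_\Omega f^2\,dA.
\]

\subsection{Filling cusps}
Let $Z$ be the Riemann surface obtained from $Y$ by filling $n-2k\geq1$ cusps. It has genus $g_0$ and $2k$ punctures. Since $g_0+k\geq2$, it carries a complete hyperbolic metric. Its cusps have disjoint neighborhoods
\[
\{(x,y)\in\R/\Z\times[1,\infty)\},\qquad ds^2=y^{-2}(dx^2+dy^2).
\]
For $T\geq1$, let $Z_T$ be the compact surface obtained by removing $\{y>T\}$ from each of them. Write $\|f\|^2=\int_{Z_1}f^2\,dA_Z$.

\begin{lemma}\label{l-fill}
There exists $\kappa>0$ such that every two-dimensional space of compactly supported Lipschitz functions on $Z$ contains some $f\neq0$ with
\[
Q_Z(f)\geq\kappa\|f\|^2.
\]
\end{lemma}
\begin{proof}
The inclusion $Y\to Z$ is holomorphic and is not a covering. By the Schwarz-Pick lemma, $dA_Y/dA_Z>1$ everywhere on $Y$. This ratio tends to infinity at the filled points, so it is at least $1+4\kappa$ on $Z_1\cap Y$ for some $\kappa>0$.

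The functions in the given space are bounded and have finite Dirichlet integral, so they restrict to elements of $H^1(Y)$. Choose $f\neq0$ with $\int_Yf\,dA_Y=0$. By the assumption on the spectrum of $Y$,
\[
\int_Z|\nabla f|^2\geq\frac14\int_Yf^2\,dA_Y\geq\frac14\int_Zf^2\,dA_Z+\kappa\|f\|^2.\qedhere
\]
\end{proof}

If $k=0$, then $Z=Z_1$ is closed. Lemma \ref{l-fill}, applied to the span of its first two eigenfunctions, gives $\lambda_1(Z)>\frac14$. We assume $k\geq1$ for the rest of this section.

\subsection{A Robin problem on the core}
For $f\in H^1(Z_T)$, define
\[
R_T(f)=Q_{Z_T}(f)-\frac12\int_{\partial Z_T}f^2\,ds.
\]
By the trace inequality, there are constants $C_T>0$ such that
\begin{equation}\label{e-gard}
R_T(f)\geq\frac12\int_{Z_T}|\nabla f|^2-C_T\int_{Z_T}f^2\,dA_Z.
\end{equation}
So $R_T$ has discrete spectrum in $L^2(Z_T)$, and its eigenfunctions are smooth up to the boundary.

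In the cusps write $f=y^{1/2}u$, and set
\[
D_T(u)=\sum_{\text{cusps}}\int_1^T\!\!\int_{\R/\Z}y\,(u_x^2+u_y^2)\,dx\,dy .
\]
We have $f_y^2-\frac{f^2}{4y^2}=yu_y^2+\frac12(u^2)_y$, and $f^2ds=u^2dx$ along each horocycle. It follows that
\begin{equation}\label{e-ground}
R_T(f)=R_1(f)+D_T(u).
\end{equation}
In the same way, $Q_Z(f)=R_1(f)+D_\infty(u)$ when $f$ has compact support in $Z$.

\begin{proposition}\label{p-robin}
For all sufficiently large $T$, the second eigenvalue of $R_T$ is positive.
\end{proposition}
\begin{proof}
Set $\epsilon_T=\big(1+\frac1{2\pi(T-1)}\big)^2-1$, and let $T>1$ be so large that $C_1\epsilon_T\leq\kappa/3$. Suppose that $R_T\leq0$ on the span $E$ of its first two eigenfunctions. By \eqref{e-ground} and \eqref{e-gard},
\begin{equation}\label{e-D}
D_T(u)\leq-R_1(f)\leq C_1\|f\|^2\qquad\text{for }f\in E.
\end{equation}
If $f\in E$ vanishes on $Z_1$, then $u$ is constant in each cusp by \eqref{e-D}, and so $f=0$. Thus $\|\cdot\|$ is a norm on $E$.

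We now associate to $f\in E$ a compactly supported function on $Z$. In each cusp write $u=u_0+u_1$, where $u_0(y)=\int_{\R/\Z}u(x,y)\,dx$. Then $D_T(u)=D_T(u_0)+D_T(u_1)$. For a parameter $T'>T$, define
\[
\tilde u=\begin{cases}
u_0+\dfrac{T-y}{T-1}\,u_1&\text{if }1\leq y\leq T,\\[8pt]
u_0(T)\,\dfrac{\log(T'/y)}{\log(T'/T)}&\text{if }T\leq y\leq T',\\[8pt]
0&\text{if }y\geq T'.
\end{cases}
\]
Let $\tilde f$ equal $f$ on $Z_1$ and $y^{1/2}\tilde u$ in the cusps. It is Lipschitz, and $f\mapsto\tilde f$ is linear and injective on $E$.

Wirtinger's inequality gives $\int u_1^2\,dx\leq(2\pi)^{-2}\int(\partial_xu_1)^2\,dx$ on each horocycle. By the triangle inequality in $L^2(y\,dx\,dy)$, we get
\[
D_T\Big(\frac{T-y}{T-1}\,u_1\Big)\leq(1+\epsilon_T)D_T(u_1).
\]
Hence
\[
D_\infty(\tilde u)\leq(1+\epsilon_T)D_T(u)+\sum_{\text{cusps}}\frac{u_0(T)^2}{\log(T'/T)}.
\]
Since $E$ is finite dimensional, we may choose $T'$ so that the last sum is at most $\frac\kappa3\|f\|^2$ for all $f\in E$. Then \eqref{e-ground} and \eqref{e-D} give
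\[
Q_Z(\tilde f)\leq R_T(f)+\epsilon_TD_T(u)+\frac\kappa3\|f\|^2\leq\frac{2\kappa}3\|\tilde f\|^2\qquad\text{for all }f\in E.
\]
As $\|\tilde f\|=\|f\|>0$ for $f\neq0$, this contradicts Lemma \ref{l-fill}.
\end{proof}

\subsection{Proof of Theorem \ref{mt-3}}
The next lemma shows that a collar obeys the same Robin bound, whatever the length of its core.

\begin{lemma}\label{l-collar}
Let $\mathcal C=[-\rho,\rho]\times\R/\Z$ with the metric $dr^2+\ell^2\cosh^2r\,d\theta^2$. Then for every $f\in H^1(\mathcal C)$,
\[
Q_{\mathcal C}(f)\geq\frac14\int_{\mathcal C}\frac{f^2}{\cosh^2r}\,dA-\frac12\int_{\partial\mathcal C}f^2\,ds.
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{l-hardy} with $w=1$ and $V=\frac12\tanh r\,\partial_r$. Here $\dv V=\frac12$ and $|V|^2=\frac14-\frac1{4\cosh^2r}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-3}]
Fix $T$ as in Proposition \ref{p-robin}. Let $H\subset H^1(Z_T)$ be the subspace of functions that are $L^2$-orthogonal to the first eigenfunction of $R_T$. Combining Proposition \ref{p-robin} with \eqref{e-gard}, we find $c>0$ such that
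\begin{equation}\label{e-coer}
R_T(f)\geq c\|f\|_{H^1(Z_T)}^2\qquad\text{for all }f\in H.
\end{equation}

Choose a pants decomposition of $Z$. Keep its Fenchel-Nielsen coordinates fixed, replace the $2k$ cusps by geodesic boundaries of length $\ell<1/T$, and glue these in pairs. The result is a closed oriented surface $X_\ell$ of genus $g_0+k$. Around each new geodesic take the collar of half-width $\rho$, where $\ell\cosh\rho=1/T$. These $k$ collars are embedded and disjoint by the collar lemma \cite[Chapter 4]{Bus92}. Let $K_\ell$ be the closure of their complement.

A pair of pants depends continuously on its boundary lengths, including at length $0$, where the equidistant curves of length $1/T$ converge to horocycles. So as $\ell\to0$ there are $(1+o(1))$-bi-Lipschitz maps $Z_T\to K_\ell$. We use them to identify the two spaces $H^1$. The form
\[
R^\ell(f)=Q_{K_\ell}(f)-\frac12\int_{\partial K_\ell}f^2\,ds
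\]
then differs from $R_T(f)$ by $o(1)\|f\|^2_{H^1(Z_T)}$. By \eqref{e-coer}, it is positive definite on $H$ for all small $\ell$.

For such $\ell$, let $f\in H^1(X_\ell)$ be nonzero with $f|_{K_\ell}\in H$. By Lemma \ref{l-collar},
\[
Q_{X_\ell}(f)\geq R^\ell(f)+\frac14\int_{X_\ell\setminus K_\ell}\frac{f^2}{\cosh^2r}\,dA>0.
\]
So $Q_{X_\ell}$ is positive definite on a subspace of codimension one. It therefore cannot be nonpositive on the span of the first two eigenfunctions of $X_\ell$, which means that $\lambda_1(X_\ell)>\frac14$.
\end{proof}

\section{Ramanujan surfaces from modular curves}\label{s-mod}
Call a pair $(N,h)$ \emph{admissible} if $3\leq N\leq226$ and one of the following holds:
\begin{enumerate}
\item $h=1$;
\item $h\in\{2,3,4\}$ and $N=pM$, where $p\geq5$ is prime, $p\nmid M$ and $M\geq3$.
\end{enumerate}
For such a pair, set
\begin{equation}\label{e-genus}
g_1=\frac{N^3}{24h}\prod_{\substack{q\mid N\\ q\text{ prime}}}\Big(1-\frac1{q^2}\Big)\qquad\text{and}\qquad g_0=1+\Big(1-\frac6N\Big)g_1.
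\end{equation}

\begin{proposition}\label{p-interval}
If $(N,h)$ is admissible, then $\Lambda(g)>\frac14$ for every integer $g\geq2$ with $g_0\leq g\leq g_1$.
\end{proposition}
\begin{proof}
We first find a torsion-free group $\Gamma\subset\mathrm{PSL}(2,\Z)$ that contains $\Gamma(N)$ with index $h$ and has all its cusps of width $N$. For $h=1$, take $\Gamma=\Gamma(N)$.

For $h>1$, choose $a\in\mathrm{SL}(2,\mathbb F_p)$ of order $h$. Consider the matrices in $\mathrm{SL}(2,\Z)$ that are congruent to the identity modulo $M$ and lie in $\langle a\rangle$ modulo $p$. Their traces are congruent to $2$ modulo $M^2\geq9$. So they include neither $-I$, nor an elliptic element, nor an element of trace $-2$. Their image $\Gamma$ in $\mathrm{PSL}(2,\Z)$ is thus torsion-free and contains $\Gamma(N)$ with index $h$. A unipotent matrix among them has order $1$ or $p$ modulo $p$. Since $h<p$, it is trivial modulo $p$, and so it lies in $\Gamma(N)$. Hence every cusp of $\Gamma$ has width $N$.

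The index of $\Gamma$ in $\mathrm{PSL}(2,\Z)$ is $12g_1$; see \cite[Chapter 3]{DS05}. So $Y=\Gamma\backslash\H$ has $n=12g_1/N$ cusps and area $4\pi g_1$. By the Gauss-Bonnet formula, its genus is $1+g_1-\frac n2=g_0$. It is covered by $\Gamma(N)\backslash\H$, so its spectrum does not meet $(0,\frac14)$ by Theorem \ref{t-bls}. Finally $k=g-g_0$ satisfies $0\leq k\leq\frac n2-1$, and Theorem \ref{mt-3} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-1}]
Table \ref{tab} lists $118$ admissible pairs with their values \eqref{e-genus}. Read it downward, one block after another. Each $g_0$ exceeds the preceding $g_1$ by at most $1$. The intervals $[g_0,g_1]$ therefore contain every integer from $0$ to $215731$, and Proposition \ref{p-interval} gives the theorem.
\end{proof}

\begin{table}[htbp]
\centering\scriptsize
\setlength{\tabcolsep}{3pt}
\begin{tabular}{rrrr|rrrr|rrrr|rrrr}
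\toprule
$N$&$h$&$g_0$&$g_1$&$N$&$h$&$g_0$&$g_1$&$N$&$h$&$g_0$&$g_1$&$N$&$h$&$g_0$&$g_1$\\
\midrule
5&1&0&5&56&1&4801&5376&99&1&33481&35640&156&1&100801&104832\\
7&1&3&14&60&1&5185&5760&106&1&35101&37206&137&1&102443&107134\\
10&1&13&30&53&1&5500&6201&97&1&35673&38024&139&1&107066&111895\\
11&1&26&55&57&1&6121&6840&105&1&38017&40320&147&1&110545&115248\\
13&1&50&91&62&1&6721&7440&114&1&38881&41040&143&1&115081&120120\\
16&1&81&128&64&1&7425&8192&112&1&40705&43008&158&1&118561&123240\\
18&1&109&162&59&1&7686&8555&103&1&42875&45526&185&2&122437&126540\\
17&1&133&204&61&1&8526&9455&120&1&43777&46080&168&1&124417&129024\\
19&1&196&285&70&1&9217&10080&133&2&45721&47880&153&1&127009&132192\\
21&1&241&336&65&1&9913&10920&111&1&47881&50616&187&2&130321&134640\\
24&1&289&384&95&3&10681&11400&118&1&48721&51330&149&1&132276&137825\\
23&1&375&506&69&1&11089&12144&109&1&50986&53955&151&1&137751&143450\\
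25&1&476&625&78&1&12097&13104&122&1&53941&56730&159&1&143209&148824\\
27&1&568&729&76&1&12601&13680&124&1&56641&59520&201&2&145861&150348\\
35&2&697&840&71&1&13651&14910&115&1&57553&60720&180&1&150337&155520\\
29&1&806&1015&73&1&14875&16206&132&1&60481&63360&157&1&155078&161239\\
31&1&1001&1240&82&1&15961&17220&128&1&62465&65536&207&2&159193&163944\\
33&1&1081&1320&77&1&17041&18480&123&1&65521&68880&161&1&163681&170016\\
60&4&1297&1440&86&1&18481&19866&175&3&67601&70000&205&2&167161&172200\\
38&1&1441&1710&88&1&19681&21120&121&1&69576&73205&178&1&170281&176220\\
40&1&1633&1920&130&3&20833&21840&134&1&71809&75174&163&1&173800&180441\\
39&1&1849&2184&123&3&21841&22960&136&1&74881&78336&171&1&178201&184680\\
51&2&2161&2448&85&1&22753&24480&140&1&77185&80640&209&2&182701&188100\\
44&1&2281&2640&94&1&24289&25944&144&1&79489&82944&184&1&187969&194304\\
46&1&2641&3036&126&2&25921&27216&127&1&81313&85344&169&1&192830&199927\\
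43&1&2850&3311&98&1&27049&28812&135&1&83593&87480&177&1&198361&205320\\
50&1&3301&3750&91&1&28561&30576&150&1&86401&90000&175&1&202801&210000\\
66&2&3601&3960&132&2&30241&31680&131&1&89376&93665&173&1&208250&215731\\
54&1&3889&4374&130&2&31249&32760&146&1&93241&97236&&&&\\
51&1&4321&4896&95&1&32041&34200&148&1&97129&101232&&&&\\
\bottomrule
\end{tabular}
\vspace{6pt}
\caption{Intervals of genera given by Proposition \ref{p-interval}}\label{tab}
\end{table}

\section{A spectral gap in every genus}\label{s-all}
In this section we prove Theorem \ref{mt-2}. By Theorem \ref{mt-1} we may assume that $g\geq215732$.

\subsection{A surface with long boundary}
\begin{lemma}\label{l-W}
For every $\gamma\geq1$, there exists a compact oriented hyperbolic surface $W$ of genus $\gamma$, whose boundary is a single geodesic of length $\ell<21.2\,\gamma$, such that for all $f\in H^1(W)$,
\[
\int_W|\nabla f|^2\geq0.205\int_Wf^2\,dA-0.21\int_{\partial W}f^2\,ds.
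\]
\end{lemma}
\begin{proof}
Take the right-angled hexagon whose sides have alternating lengths $2\arcsinh1$ and $2\arcsinh\frac12$. Call the long sides \emph{bases} and the short ones \emph{seams}. The perpendiculars from its center to its sides cut it into six trirectangles with acute angle $\frac\pi3$. By \cite[Theorem 2.3.1]{Bus92}, the distance $d$ from the center to a base satisfies $\cosh d\,\sin\frac\pi3=\frac{\sqrt5}2$. Hence $\sinh d=\sqrt{2/3}$.

A closed surface of genus $\gamma$ has a triangulation with one vertex and $4\gamma-2$ triangles. Glue $4\gamma-2$ hexagons along their seams in this pattern. We obtain a surface $W$ of genus $\gamma$ with one boundary geodesic, of length $6(4\gamma-2)\arcsinh1<21.2\,\gamma$.

Join the center of each hexagon to the midpoints of its seams. This cuts $W$ into convex pentagons, each with one base. On such a pentagon $P$, let $r$ be the distance to the base. It is a convex function and is at most $d$ at the vertices, so $\sinh r\leq\sqrt{2/3}<0.84$ on $P$. Set
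\[
V=-\frac{0.21-\frac14\sinh r}{\cosh r}\,\partial_r .
\]
Then $\dv V=\frac14$, $|V|\leq0.21$, and $V$ points toward the base. Thus $\langle V,\nu\rangle$ equals $0.21$ on the base, vanishes on the two half-seams, and is nonpositive on the other two sides. Since $\frac14-0.21^2>0.205$, we conclude by applying Lemma \ref{l-hardy} with $w=1$ and summing over the pentagons.
\end{proof}

\subsection{Construction of the surface}
Apply Theorem \ref{t-prime} to $x=\frac{16597}{16598}(12g-13)$. It gives a prime $p>2.5\cdot10^6$ with
\[
0<12g-13-p<\frac p{16597}.
\]
Let $Y=\Gamma^0(p)\backslash\H$, where $\Gamma^0(p)$ consists of the matrices whose upper right entry is divisible by $p$. This orbifold has two cusps, and its genus $g_0$ satisfies $\frac{p-13}{12}\leq g_0\leq\frac{p+1}{12}$; see \cite[Chapter 3]{DS05}. The region $\R/p\Z\times(1,\infty)$ embeds in $Y$ as a neighborhood of the cusp $\infty$.

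The integer $\gamma=g-g_0$ satisfies $1\leq\gamma\leq\frac1{12}\big(\frac p{16597}+26\big)$. Let $W$ and $\ell$ be given by Lemma \ref{l-W}. Then
\[
\omega\overset{\mathrm{def}}{=}\frac\ell p<\frac1{8000}.
\]

\begin{Cons*}
Set $y_0=1.1$ and $y_1=1800$. For $y\geq y_0$, define
\[
z(y)=\arctan(\omega y_0)+\omega(y-y_0)\qquad\text{and}\qquad m(y)=\frac{\omega}{\sin z(y)}.
\]
We have
\begin{equation}\label{e-z}
(1-10^{-8})\,\omega y\leq z(y)\leq\omega y\qquad\text{and}\qquad\omega y_1<0.225 .
\end{equation}
Let $y_2>y_1$ be the solution of $z(y_2)=\frac\pi2$. On the cylinder $\R/p\Z\times[y_0,y_2]$, the metric $m^2(dx^2+dy^2)$ has curvature $-1$. The circle $y=y_2$ is a geodesic of length $\ell$, and we glue $W$ to it isometrically.

Let $Y_0$ be $Y$ with the part $\{y>y_0\}$ of the cusp $\infty$ removed. Multiply its metric by $a^2=1+\omega^2y_0^2$, and attach it to the cylinder along $y=y_0$. The functions $m(y)$ and $a/y$ have the same value and the same derivative at $y_0$. So we obtain a $C^1$ metric $\hat g$ with curvature at least $-1$. Filling the remaining cusp gives a closed Riemann surface $X$ of genus $g$.
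\end{Cons*}

The metric $\hat g$ is singular only at the filled cusp and at the cone points, whose angles are less than $2\pi$. At these points $d\hat A/dA_X\to\infty$. Lemma \ref{l-ahl} then gives
\begin{equation}\label{e-area}
dA_X\leq d\hat A.
\end{equation}

\subsection{Proof of Theorem \ref{mt-2}}
Divide the cylinder into $B=\{y_0\leq y\leq y_1\}$ and $F=\{y_1\leq y\leq y_2\}$. On $B$ set
\[
t=\log\frac y{y_0},\qquad L=\log\frac{y_1}{y_0}>7.4,\qquad\chi=1-\frac{t^2}{L^2}.
\]
For $f\in C^\infty(X)$, define $\tilde f\in H^1(Y)$ to be $f$ on $Y_0$, $\chi f$ on $B$, and $0$ on $\{y\geq y_1\}$. Write $\mu=\frac{975}{4096}$.

\begin{proposition}\label{p-main}
For every $f\in C^\infty(X)$,
\[
\int_X|\nabla f|^2\geq\int_Y|\nabla\tilde f|^2-\mu\int_Y\tilde f^2\,dA_Y+0.201\int_Xf^2\,d\hat A.
\]
\end{proposition}
\begin{proof}
We estimate the Dirichlet integral separately on $W\cup F$, on $B$ and on $Y_0$.

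(1). On $F$, the distance $r$ to $\partial W$ satisfies $\cosh r=1/\sin z$. Take
\[
V=\frac{0.45\sinh r+0.21}{\cosh r}\,\partial_r .
\]
Then $\dv V=0.45$ and $|V|^2\leq0.45^2+0.21^2$, so $\dv V-|V|^2>0.203$. On $\partial W$ we have $\langle V,\nu\rangle=-0.21$. On the circle $y=y_1$, the bound $\cot z\leq1/z$ and \eqref{e-z} give
\[
\langle V,\nu\rangle\,ds=\omega\,(0.45\cot z+0.21)\,dx\leq\frac{dx}{2y_1}.
\]
Add Lemma \ref{l-hardy} for $F$, with $w=1$, to Lemma \ref{l-W}. The terms on $\partial W$ cancel, and
\begin{equation}\label{e-1}
\int_{W\cup F}|\nabla f|^2\geq0.203\int_{W\cup F}f^2\,d\hat A-\frac1{2y_1}\int_{y=y_1}f^2\,dx.
\end{equation}

(2). On $B$ we use the flat metric, and primes denote derivatives in $y$. Since $\chi'(y_0)=0$ and $\chi(y_1)=0$, integration by parts gives
\[
\int_B\chi^2|\nabla f|^2=\int_B|\nabla(\chi f)|^2+\int_B\chi\chi''f^2\,dx\,dy.
\]
Lemma \ref{l-hardy} with $w=1-\chi^2$ and $V=-\frac1{2y}\partial_y$ gives
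\[
\int_B(1-\chi^2)|\nabla f|^2\geq\int_B\Big(\frac{\chi\chi'}y+\frac{1-\chi^2}{4y^2}\Big)f^2\,dx\,dy+\frac1{2y_1}\int_{y=y_1}f^2\,dx.
\]
Add these two relations and use $\chi''+\chi'/y=-2/(Ly)^2$. We obtain
\begin{equation}\label{e-2}
\int_B|\nabla f|^2\geq\int_B|\nabla\tilde f|^2-\mu\int_B\tilde f^2\,dA_Y+\int_B\frac{Uf^2}{y^2}\,dx\,dy+\frac1{2y_1}\int_{y=y_1}f^2\,dx,
\end{equation}
where
\[
U=\frac14-\frac{49}{4096}\chi^2-\frac{2\chi}{L^2}\geq\frac14-0.0485\,\chi.
\]
If $t\leq L/2$, then $y<45$, so $(my)^2<1.001$ by \eqref{e-z}, while $U\geq0.2015$. If $t\geq L/2$, then $\chi\leq\frac34$, so $U>0.213$, while $(my)^2<1.02$ by \eqref{e-z}. In both cases $U\geq0.201\,(my)^2$. The third term on the right of \eqref{e-2} is therefore at least $0.201\int_Bf^2\,d\hat A$.

(3). On $Y_0$ we have $\tilde f=f$ and $d\hat A=a^2dA_Y$, with $0.201\,a^2<\mu$. Hence
\begin{equation}\label{e-3}
\int_{Y_0}|\nabla f|^2\geq\int_{Y_0}|\nabla\tilde f|^2-\mu\int_{Y_0}\tilde f^2\,dA_Y+0.201\int_{Y_0}f^2\,d\hat A.
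\end{equation}
The proposition is the sum of \eqref{e-1}, \eqref{e-2} and \eqref{e-3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-2}]
In the span of the first two eigenfunctions of the hyperbolic metric on $X$, choose $f\neq0$ with $\int_Y\tilde f\,dA_Y=0$. By Theorem \ref{t-ks}, we have $\int_Y|\nabla\tilde f|^2\geq\mu\int_Y\tilde f^2\,dA_Y$. Proposition \ref{p-main} and \eqref{e-area} now give
\[
\lambda_1(X)\int_Xf^2\,dA_X\geq\int_X|\nabla f|^2\geq0.201\int_Xf^2\,d\hat A\geq0.201\int_Xf^2\,dA_X.
\]
Therefore $\lambda_1(X)\geq0.201>\frac15$.
\end{proof}

\end{document}
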